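# Non-perturbative renormalization for the Yukawa₃ model: ultraviolet limit, axioms and mass gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the pseudoscalar Yukawa model in three space-time dimensions. On a torus we prove that the ultraviolet cut-off can be removed for every value of the coupling, after renormalizing only the boson mass and the vacuum energy. For small coupling we then take the infinite volume limit. The resulting theory satisfies all the Osterwalder–Schrader axioms, has a mass gap, and is not Gaussian. The ultraviolet analysis includes bounds on graphs similar to those used by Fabbri, Mastropietro and Renzi for massive QED$_2$: the boson is integrated out, and its non-locality improves the fermionic power counting. In three dimensions we apply this to finitely many orders only. The remainder is controlled by a concavity inequality, which follows from an exact chiral identity of the regularized model.

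## 1. Introduction and main result

The *Yukawa model* couples a Dirac fermion to a real boson. In three dimensions its pseudoscalar version has the formal Euclidean action
$$\int_{\mathbb R^3}d^3x\,\Big(\tfrac12|\nabla\phi|^2+\tfrac12M^2\phi^2+\bar\psi\,(\gamma\cdot\partial+m+ig\gamma_4\phi)\,\psi\Big).\tag{1.1}$$
Here $m,M>0$, the $\gamma_1,\dots,\gamma_5$ are anticommuting Hermitian $4\times4$ matrices with square $1$, and $\gamma\cdot\partial=\sum_{\mu\le3}\gamma_\mu\partial_\mu$. The model is super-renormalizable and is expected to define a relativistic quantum field theory. A construction should establish that:

**a)** the ultraviolet cut-off can be removed, with local counterterms;

**b)** the infinite volume limit exists and satisfies the Osterwalder–Schrader (OS) axioms, rotation invariance included;

**c)** there is a mass gap;

**d)** the limit is interacting.

We prove **a)** for all $g$, and **b)**–**d)** for small $g$.

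### 1.1 Previous results on the Yukawa model

**Perturbative results.** The boson mass diverges at orders $g^2,g^4$, and the vacuum energy at orders $g^2,g^4,g^6$. In three dimensions the series in $g$ is expected to diverge [Pa].

**Two dimensions.** Seiler [Se] constructed the Schwinger functions of Yukawa$_2$ in finite volume, by bounding the fermionic determinant. The axioms were proved at weak coupling in [MS1, CR]. Lesniewski [Le] integrated out the boson instead, and obtained a convergent fermionic expansion. Fabbri, Mastropietro and Renzi [FMR] recently developed this second approach for lattice massive QED$_2$. Stochastic quantization has been applied to Yukawa$_2$ [CHP] and to the two-dimensional Yang–Mills–Higgs model [BCHZ].

**Three dimensions.** For $\phi^4_3$ the axioms and the mass gap have been known since 1976 [FO]. With fermions, the closest earlier result is the analysis of the ultraviolet stability of Yukawa$_3$ by Magnen and Sénéor [MS2]. See also [CFMS] for the Gross–Neveu model with many flavours, and [Di] for the ultraviolet stability of QED$_3$. To our knowledge, the construction of Yukawa$_3$ with properties **a)**–**d)** has remained open.

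### 1.2 The regularized Yukawa₃ model

A *torus* is a quotient $\mathbb T=\mathbb R^3/\Gamma$ together with a homomorphism $\sigma:\Gamma\to\{\pm1\}$. Bosons are periodic, and spinors satisfy $u(x+z)=\sigma(z)u(x)$ for $z\in\Gamma$. A *direction* is a unit vector $n$ such that $\Gamma\cap n^\perp$ has rank two. We only consider tori that have a direction. The model is defined by the following data.

1. **Cut-off.** Fix a smooth radial probability density $\varrho$ on $\mathbb R^2$, supported in $|y|\le\frac12$. For large $K$, let $\zeta$ be the convolution with $K^2\varrho(Ky)$ along the plane $n^\perp$. For a real field $f$ and $t>0$ set
$$[f]=\gamma_4\,\zeta f\zeta,\qquad \mathcal D_f=-i\gamma\cdot\partial+[f],\qquad S_t(f)=(t+i\mathcal D_f)^{-1}.$$
We write $S_t=S_t(0)=(t-\gamma\cdot\partial)R_t$, where $R_t=(t^2-\Delta)^{-1}$.

2. **Determinant.** Set
$$\ell_t(f)=\log{\det}_2(1+iS_t[f]),\qquad X_k(t)=\mathrm{Tr}\,(iS_t[f])^k,\qquad X_k=X_k(m).$$
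All fields below are continuous in $x\cdot n$, with values in $H^{-2}$ of the cross-section. Hence $[f]=wFw$ with $F$ bounded and $w=(1-\Delta_\perp)^{-1}$. Since $S_tw$ is Hilbert–Schmidt, these expressions are well defined for $k\ge2$. Unless stated otherwise, $f=g\phi$.

3. **Counterterms.** They are defined with the kernels on $\mathbb R^3$, so they depend neither on $\mathbb T$ nor on $n$. The kernel of the quadratic form $-X_2$ in $f$ is the *bubble*
$$B_K(x)=4\big(|\nabla\zeta^2R_m(x)|^2+m^2(\zeta^2R_m(x))^2\big)\ge0 .$$
Let
$$\Pi_K(k)=\hat B_K(0)-\hat B_K(k)\ge0,\qquad \lambda_K(k)=k^2+M^2+g^2\Pi_K(k),\qquad \hat G_K=1/\lambda_K .$$
Let $N_K(x-y)$ be the expectation, for the Gaussian field of covariance $G_K$, of the second derivative of $-X_4/4$ with respect to $\phi(x),\phi(y)$. It is a finite sum of two-loop graphs. The bare mass is
$$M_K^2=M^2+g^2\hat B_K(0)+\nu_K,\qquad \nu_K=\int N_K .$$
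The vacuum energy $e_K$ is defined in Section 3.

4. **Free energies.** For a symbol $\lambda$ let $\mathfrak f(\lambda)=-\frac12|\mathbb T|\sum_{z\in\Gamma\setminus0}(\log\lambda)^\vee(z)$. Let $\mathfrak f_F=2|\mathbb T|\sum_{z\ne0}\sigma(z)(\log(k^2+m^2))^\vee(z)$.

With $\mathbb E^0$ the expectation for the free boson of mass $M_K$, the partition function is
$$Z_K(\mathbb T)=e^{\mathfrak f(k^2+M_K^2)+\mathfrak f_F-e_K|\mathbb T|}\;\mathbb E^0e^{\ell_m(g\phi)} .$$
For a monomial $F=\prod_i\phi(h_i)\prod_j\psi(u_j)\bar\psi(v_j)$ with smooth test functions, the correlation is
$$\langle F\rangle_{K,\mathbb T}=\frac{\mathbb E^0\big[e^{\ell_m(g\phi)}\prod_i\phi(h_i)\,\det\langle u_j,S_m(g\phi)v_l\rangle\big]}{\mathbb E^0e^{\ell_m(g\phi)}}.\tag{1.2}$$
Monomials with unequal numbers of $\psi$ and $\bar\psi$ have expectation zero.

### 1.3 Exact identities

The cut-off preserves the self-adjointness of $\mathcal D_f$ and the chiral identity $\gamma_5\mathcal D_f\gamma_5=-\mathcal D_f$. As in [VW], it follows that
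$$S_t(f)^*=\gamma_5S_t(f)\gamma_5,\qquad \|S_t(f)\|\le1/t,\qquad \det(t+i\mathcal D_f)=\det(t^2+\mathcal D_f^2)^{1/2}.\tag{1.3}$$
The last identity holds after restriction to finitely many momenta, and it shows that $\ell_t$ is real. At second order it identifies the bubble at zero momentum with a tadpole,
$$\hat B_K(0)=4\,\zeta^4R_m(0),\tag{1.4}$$
as one also checks by Plancherel's formula. Finally, conjugation by $\gamma_4\gamma_5$ changes $f$ into $-f$. Hence all traces of odd order in $f$ vanish.

### 1.4 The ultraviolet limit

**Theorem 1.1.** *Let $m,M>0$ and $g\ge0$, and let $\mathbb T$ be a torus.*

1. *The limits $Z(\mathbb T)=\lim_{K\to\infty}Z_K(\mathbb T)\in(0,\infty)$ and $\langle F\rangle_{\mathbb T}=\lim_{K\to\infty}\langle F\rangle_{K,\mathbb T}$ exist and do not depend on the direction $n$.*
2. *Let $\phi$ be the Gaussian field with covariance $1/\lambda_\infty$, where $\lambda_\infty=\lim\lambda_K$. There are a random variable $U$, with $e^U\in L^p$ for all $p<\infty$, and a random operator $\mathsf S$, with $\|\mathsf S\|\le1/m$, such that*
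$$\langle F\rangle_{\mathbb T}=\mathbb E\Big[e^U\prod_i\phi(h_i)\det\langle u_j,\mathsf Sv_l\rangle\Big]\Big/\,\mathbb Ee^U .$$
3. *As $g\to0$, $e^U\to1$ in every $L^p$ with $p<\infty$, and $Z(\mathbb T)$ tends to its value at $g=0$.*

**Remark 1.2.**

**1)** There is no renormalization of the fermion mass, of the coupling or of the wave functions.

**2)** By item 1, the limit is covariant under rotations of the torus. Moreover, a given cut-off is reflection positive in one direction only, but on a rectangular torus the limit inherits this property in all three. Both facts are essential in Section 6.

### 1.5 Sketch of the proof

Our bounds on graphs use a power counting similar to that of [FMR], which has its roots in [Le]. Once the boson is integrated out, one has a purely fermionic theory. Every boson line inside a cluster of fermion lines gives a dimensional gain, because the boson propagator is less singular than a delta function. For the few terms where this does not suffice, one extracts the line and uses an exact identity of the regularization. Sections 2 and 3 carry this out in three dimensions.

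We use these bounds only up to a fixed order, and two further steps replace the summation of the series. First, for an auxiliary fermion mass $\mu$ equal to a small power of $K$, the determinant is perturbative with overwhelming probability. This shows that doubling $K$ changes the interaction by at most $K^{-\beta}$, outside a set of probability $Ce^{-K^\beta}$. Second, by (1.3) the determinant obeys a concavity inequality, similar in spirit to the bounds of [Se], in which the linear divergence cancels by (1.4). Gaussian isoperimetry, used as in [FOb], then bounds the Boltzmann factor by $e^{K^\varepsilon}$ in $L^p$, for every $\varepsilon>0$. Nelson's argument [Ne] combines the two estimates.

### 1.6 The infrared problem and construction of the model

Let $\mathbb T_j$ be the cubic torus of side $2^j$ with antiperiodic fermions.

**Theorem 1.3.** *For all $m,M>0$ there are $g_0,m_0>0$ such that, for $0<g\le g_0$, the following hold.*

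1. *The limits $\langle F\rangle=\lim_j\langle F\rangle_{\mathbb T_j}$ exist for compactly supported test functions, and extend to tempered distributions.*
2. *They satisfy the OS axioms: the linear growth condition, Euclidean covariance, reflection positivity, graded symmetry and clustering.*
3. *The reconstructed Wightman theory has a unique vacuum, and its Hamiltonian has no spectrum in $(0,m_0)$.*
4. *The truncated three-point function of $\phi,\psi,\bar\psi$ is not zero.*

The proof uses no cluster expansion. It rests on Nelson's symmetry between space and time [Gu], iterated by doubling the sides of the torus, and on chessboard estimates [FILS]. We recall doubling iterations of this kind from work on two-dimensional transfer matrices, and we do not claim that device as new.

Strong coupling in infinite volume is not treated here. Neither is the scalar interaction $\bar\psi\psi\phi$, for which the bound in (1.3) fails.

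**Organization of the paper.** Section 2 contains the bounds on graphs, Section 3 the renormalization, and Section 4 the estimates on the complete determinant. Theorems 1.1 and 1.3 are proved in Sections 5 and 6. The appendices contain the bounds on the propagators and the trace formulas.

## 2. Integration of the boson field

In Sections 2–5 the torus is fixed, $K$ is large, and constants are uniform for $g$ in a bounded interval. We write $\|\cdot\|_q$ for norms of functions, $\|\cdot\|_{(q)}$ for Schatten norms, and $\|\cdot\|_{L^p}$ for norms of random variables. All fields are built from one white noise $\xi$ on $\mathbb T$, by $\phi=\phi_K=\lambda_K^{-1/2}\xi$.

We compare two cut-offs $K\le K'\le2K$, possibly with different directions. The symbol $\delta$ denotes the change in a quantity when some occurrences of the first cut-off are replaced by the second. We write $G$ for any of the covariances among $\phi_K$ and $\phi_{K'}$.

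### 2.1 The propagators

**Lemma 2.1.** *Let $t\ge m$ and $j\in\{0,1,2\}$. Let $s=\zeta^jS_t$, and let $s^e=t\zeta^jR_t$ be its even part. On $\mathbb R^3$ and on $\mathbb T$, for $0<\theta\le1$,*
$$|s(x)|\le C|x|^{-2},\qquad |s^e(x)|\le C_\theta t^\theta|x|^{\theta-2},\qquad |\nabla s(x)|\le C|x|^{-3}\ \text{ if }|x|\ge2/K.\tag{2.1}$$
*If $j\ge1$, also $|s(x)|\le C(|x|+1/K)^{-2}$. The kernel $\delta s$ obeys (2.1) with $\theta=1$ and an extra factor $(K|x|)^{-1/4}$.*

*The kernel $G$ is even, bounded by $C|x|^{-1}$, and uniformly $\frac12$-Hölder away from the origin. The kernel $\delta G$ obeys the same bounds with an extra factor $K^{-1/4}$. On $\mathbb R^3$, the bounds on $s$ hold with exponential decay at infinity, and those on $G$ with decay faster than any power.*

The proof is in Appendix A.

Fix a smooth even function $\chi$, equal to $1$ near the origin and supported in $|x|<\frac1{20}\min_{z\in\Gamma\setminus0}|z|$. Every propagator, on $\mathbb T$ or on $\mathbb R^3$, is the sum of a *singular part* and a *regular part*. The singular part is $\chi$ times the kernel on $\mathbb R^3$. The regular parts are bounded in $C^1$ for fermions and in $C^{1/2}$ for bosons, and their changes $\delta$ are $O(K^{-1/4})$ in these norms.

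### 2.2 Standard dimensional bounds

A *loop* is a trace $\mathrm{Tr}(S_tV_1\cdots S_tV_v)$ in which each $V_i$ is either $[f]$ or a constant matrix. In the second case we call $V_i$ a *blank* vertex. Integrating out the boson in a product of loops gives a sum of graphs, in which the non-blank vertices are paired by lines $g^2G$. We also use open chains in place of loops. Graphs on $\mathbb R^3$ have a single loop, and their value is taken per unit volume.

A line bounded by $C|x|^{-\alpha}$ has *exponent* $\alpha$. Thus fermion lines have exponent $2$, boson lines $1$, and regular parts $0$. The *dimension* of a set $X$ of $v\ge2$ vertices is
$$D(X)=\sum_{\text{lines inside }X}\alpha\;-\;3(v-1).$$

If all dimensions are negative, the graph converges absolutely [We]. Indeed, organize the points into a hierarchy of clusters, the cluster $X$ having diameter of order $2^{-h_X}$. A hierarchy contributes at most $C\prod_X2^{(h_X-h_{X'})D(X)}$, where $X'$ is the next larger cluster, and this is summable over the scales. On $\mathbb R^3$, large distances are controlled by the decay of the fermion lines.

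Suppose $X$ contains $n_B\le v/2$ boson lines. If $X$ is a union of loops, it contains $v$ fermion lines. Otherwise it contains at most $v-1$. Hence
$$D(X)=3+n_B-v\ \text{ for a union of loops},\qquad D(X)\le1+n_B-v\ \text{ otherwise.}\tag{2.2}$$
A local quartic interaction would give $3n_B$ in place of $n_B$; this is the dimensional gain. In the second case $D(X)\le-1$, with one exception: the *self-energy pair*, two vertices joined by a fermion line and a boson line, has $D=0$.

**Lemma 2.2.** *Suppose that all dimensions are $\le0$, and that each set of dimension $0$ contains a line of exponent $\alpha>0$ bounded by $C(|x|+1/K)^{-\alpha}$. Then the graph is $O(K^\varepsilon)$ for every $\varepsilon>0$. So is the $L^q$ norm of its integrand, for some $q=q(\varepsilon)>1$.*

*Proof.* Use $(|x|+1/K)^{-\alpha}\le K^{\varepsilon'}|x|^{-\alpha+\varepsilon'}$ with $\varepsilon'$ small. All dimensions become negative, and they stay negative when the exponents are multiplied by $q$ close to $1$. ∎

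### 2.3 Improved bounds: the fermion self-energy

In the next lemma, propagators may be replaced by their singular or regular parts. A boson line may also be replaced by a function $w$ with $|w|\le C|x|^{\alpha}$ and $|\delta w|\le CK^{-1/4}|x|^\alpha$, where $\alpha\geq0$. Such a line has exponent $-\alpha$.

**Lemma 2.3.** *Suppose that $D(X)<-\frac14$ for every $X$ other than the self-energy pairs. Then the value of the graph is $O(t)$, and its change $\delta$ is $O(t^2K^{-1/4})$.*

*Proof.* Extract a self-energy pair, with kernel $\Sigma(y)=\gamma_4\zeta^2S_t(y)\gamma_4\,G(y)$, together with the next fermion line $s$. We claim that
$$|\Sigma*s(x)|\le C_\theta t^\theta|x|^{-2},\qquad |\delta(\Sigma*s)(x)|\le CtK^{-1/4}|x|^{-9/4}.\tag{2.3}$$

The region $|y|>|x|/2$ contributes at most $C\int_{|y|>|x|/2}|y|^{-3}|x-y|^{-2}dy\le C|x|^{-2}$. Now let $|y|\le|x|/2$.

- If $|x|\le4/K$, the bound $|\Sigma(y)|\le CK^2/|y|$ gives $C|x|^{-2}$.
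- If $|x|>4/K$, split $\Sigma$ into its odd and even parts. In the odd part we may replace $s(x-y)$ by $s(x-y)-s(x)=O(|y||x|^{-3})$, which gives $C|x|^{-2}$. Since $G$ is even, the even part is $O(t^\theta|y|^{\theta-3})$, which gives $C_\theta t^\theta|x|^{-2}$.

This proves the first bound. For $|x|\le4/K$ it implies the second. For $|x|>4/K$, repeat the computation with $\delta$ acting on one factor at a time. If $s$ is a regular part, the same argument gives (2.3) without the powers of $|x|$.

Thus each self-energy pair can be replaced by a blank vertex, with $\Sigma*s$ in place of $s$. This removes one vertex and lines of total exponent $3$. So every dimension of the new graph is one of the old dimensions, and is less than $-\frac14$. The change $\delta$ is a telescopic sum in which one exponent is raised by at most $\frac14$, so it converges too. Choose $\theta$ so that the factors $t^\theta$ multiply to at most $Ct$. ∎

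We also use Gaussian hypercontractivity [Ja]. For polynomials $Y$ of degree at most $d$, all the norms $L^p$, $1\le p<\infty$, are equivalent, and
$$\mathbb P\big(|Y|>r\|Y\|_{L^2}\big)\le Ce^{-cr^{2/d}}.\tag{2.4}$$

## 3. Bounds for the relevant and marginal terms

We first move the bubble into the Gaussian measure. Let $\lambda^0_K=k^2+M_K^2=\lambda_K+g^2\hat B_K+\nu_K$, and let $q_K=\log(\lambda_K^0/\lambda_K)-\nu_K/\lambda_K$. The function $q_K$ is integrable, and summable over the dual lattice, since $\hat B_K$ and $1/\lambda_K$ are square integrable and square summable.

Comparing mode by mode, the density of the free field of mass $M_K$ with respect to the law of $\phi_K$ is
$$\exp\Big(-\tfrac12g^2\langle\phi,B_K\phi\rangle-\tfrac12\nu_K:\!\|\phi\|_2^2\!:+\tfrac12\textstyle\sum_kq_K(k)\Big).$$
Set $r_K=\sum_{z\ne0}G_K(z)$. Poisson summation, justified in Appendix A, gives
$$\tfrac12\textstyle\sum_kq_K(k)=\tfrac12|\mathbb T|\check q_K(0)+\mathfrak f(\lambda_K)-\mathfrak f(\lambda_K^0)-\tfrac12\nu_Kr_K|\mathbb T| .$$

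Let $e_K'$ be the value on $\mathbb R^3$ of the graphs of $\mathbb E(-X_4/4-X_6/6)$, and define $e_K=\fr12\check q_K(0)+e'_K$. Then
$$Z_K=e^{\mathfrak f(\lambda_K)+\mathfrak f_F}\,\mathbb Ee^{U_K},\tag{3.1}$$
where
$$U_K=\ell_m(g\phi)-\tfrac12g^2\langle\phi,B_K\phi\rangle-\tfrac12\nu_K\big(:\!\|\phi\|^2_2\!:+\,r_K|\mathbb T|\big)-e'_K|\mathbb T|.$$
The weight in (1.2) becomes $e^{U_K}$ as well. We write
$$U_K=P_K+\Lambda(m),\qquad \Lambda(t)=\ell_t(f)+\sum_{k=2,4,6}X_k(t)/k,$$
so that $P_K$ is a polynomial of degree six.

Lemma 2.2 gives $|\nu_K|\le C_\varepsilon g^4K^\varepsilon$. Since $\hat B_K(0)\ge cK$, the bare mass is positive for large $K$.

**Proposition 3.1.** *$\|P_K\|_{L^2}\le Cg^2$ and $\|\delta P_K\|_{L^2}\le CK^{-1/8}$.*

The rest of this section is the proof. We call a quantity *convergent* if it obeys these two bounds.

### 3.1 The polarization bubble

The quadratic term is $\frac12g^2\langle\phi,\tilde B\phi\rangle$, where $\tilde B$ is the bubble on $\mathbb T$ minus the periodization of $B_K$. Near the origin, the kernel $\zeta^2R_m$ on $\mathbb T$ differs from the one on $\mathbb R^3$ by a smooth even function, whose gradient is $O(|x|)$. Hence
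$$|\tilde B|\le C|x|^{-1},\qquad|\delta\tilde B|\le CK^{-1/4}|x|^{-5/4}.$$
So $\tilde B$ and $\tilde BG$ are bounded in $L^1(\mathbb T)$, with changes $O(K^{-1/4})$. Since $G$ has the same properties in $L^2(\mathbb T)$, the term is convergent.

### 3.2 The boson self-energy

The projection of $-X_4/4$ on the second Wiener chaos is $\frac12:\!\langle\phi,N^{\mathbb T}\phi\rangle\!:$, where $N^{\mathbb T}$ is $N_K$ computed on the torus. Together with the counterterm, it has the symbol
$$\int_{\mathbb T}N^{\mathbb T}(x)(\cos kx-1)\,dx+\Big(\int_{\mathbb T}N^{\mathbb T}-\nu_K\Big).\tag{3.2}$$
In the graphs of $\int N$ the full set of vertices has dimension $0$. Since $|\cos kx-1|\le2|k|^{1/3}|x|^{1/3}$, Lemma 2.3 applies to the first term of (3.2), with a factor $|k|^{1/3}$.

In the second term, split every line into its singular and regular parts. Let $N^\chi$ be the contribution in which all lines are singular. By the choice of $\chi$, it is the same on $\mathbb T$ and on $\mathbb R^3$. In all other contributions the full set has dimension at most $-1$. Therefore
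$$\textstyle\int N^{\mathbb T}-\int N^\chi\quad\text{and}\quad\nu_K-\int N^\chi\quad\text{are convergent.}\tag{3.3}$$
So (3.2) is $O(\langle k\rangle^{1/3})$, and its change is $O(K^{-1/4}\langle k\rangle^{1/3})$. Since $\sum_k\langle k\rangle^{2/3-4}<\infty$, this term is convergent.

### 3.3 The vacuum energy

We must treat
$$|\mathbb T|^{-1}\mathbb E(-X_4/4-X_6/6)-e'_K-\tfrac12\nu_Kr_K.$$
Split all lines again. The contributions with only singular lines cancel between $\mathbb T$ and $\mathbb R^3$.

For $X_6$ the full set has dimension $0$, so one regular line suffices for Lemma 2.3. For $X_4$ it has dimension $1$. There, one regular fermion line suffices, and so do two regular boson lines.

It remains to consider the terms of $X_4$ whose only regular line is one boson line $\rho$. Gaussian integration by parts gives $|\mathbb T|^{-1}\mathbb E(-X_4/4)=\frac14\int NG$, which is a symmetric quadratic form in the two boson lines. So these terms add up to
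$$\tfrac12\int N^\chi\rho=\tfrac12\int N^\chi\,(\rho-\rho(0))+\tfrac12\rho(0)\int N^\chi .$$
The first integral on the right is convergent by Lemma 2.3, because $\rho-\rho(0)$ has exponent $-\frac12$. On $\mathbb R^3$ we have $\rho(0)=0$. On $\mathbb T$ we have $\rho(0)=r_K$, and the last term combines with $-\frac12\nu_Kr_K$ into a convergent quantity, by (3.3).

### 3.4 The remaining terms

These are the fourth chaos of $X_4$, and $X_6-\mathbb EX_6$. Their covariances are sums of graphs with two loops. In the first case no boson line lies inside a single loop, and in the second case at most two do. By (2.2), Lemma 2.3 applies. Expanding $\mathbb E(\delta Y)^2$ into four covariances gives $O(K^{-1/4})$ for each of these two terms $Y$. This completes the proof of Proposition 3.1. ∎

## 4. The complete determinant

### 4.1 Operator bounds

Let $|S_t|=R_t^{1/2}$, and set
$$A_t=|S_t|^{1/2}[f]\,|S_t|^{1/2},\qquad T_k(t)=(-iS_t[f])^kS_t .$$
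The operator $S_t$ is $|S_t|$ times a commuting unitary, and $\|S_t\|_{(4)}\le C$ for $t\ge m$. Hence, if $\|A_t\|_{(8)}\le\frac12$, Hölder's inequality gives
$$S_t(f)=\sum_{k\ge0}T_k(t),\qquad \|T_k(t)\|_{(4)}\le C\|A_t\|_{(8)}^k,\tag{4.1}$$
$$\Lambda(t)=-\sum_{k\ge8}X_k(t)/k,\qquad |X_k(t)|\le\|A_t\|_{(8)}^k.\tag{4.2}$$

**Lemma 4.1.** *For $m\le t\le K$ and $\varepsilon>0$,*
$$\mathbb E\|A_t\|_{(8)}^8\le C_\varepsilon g^8K^\varepsilon t^{-1/2}.$$
*Consequently, if $\mu=K^a$ with $0<a<1$, then $\|A_\mu\|_{(8)}\le\mu^{-1/32}$ outside a set of probability $C\exp(-c\mu^{1/32})$.*

*Proof.* The kernel of $|S_t|$ on $\mathbb R^3$ is at most $C|x|^{-2}e^{-t|x|/2}$. Averaging over the plane $n^\perp$ gives
$$|\zeta^2|S_t|(x)|\le C\big(1+|\log|x\cdot n||\big)\,(|x|+1/K)^{-2}e^{-ct|x|}.$$
The expectation of $\mathrm{Tr}A_t^8$ is a sum of graphs with these fermion lines. By (2.2), all sets other than the self-energy pairs have dimension at most $-1$.

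Choose one fermion line that is not in a self-energy pair, and on it use $e^{-ct|x|}\le C(t|x|)^{-1/2}$. The logarithms belong to every $L^{q'}$ with $q'<\infty$, so Hölder's inequality and Lemma 2.2 give the first claim. The second follows from (2.4). ∎

**Lemma 4.2.** *For $t\ge m$ and $\eta\in H^1(\mathbb T)$, $\ \|[\eta]\,|S_t|^{1/2}\|_{(8)}\le C\|\eta\|_{H^1}$.*

*Proof.* Let $p_j$ be the projections on the dyadic shells of momenta. Write $\eta=\sum\eta_i$ accordingly, and put $c_i=2^i\|\eta_i\|_2$. Interpolation between $q=2$ and $q=\infty$ gives $\|\eta_ip_j\|_{(q)}\le C2^{3j/q}\|\eta_i\|_q$, as in [Si, Ch. 4].

For $i\le j$ take $q=8$ and use $\|\eta_i\|_8\le C2^{i/8}c_i$. For $i>j$ take $q=2$. This yields
$$2^{-j/2}\|\eta p_j\|_{(8)}\le C\sum_i2^{-|i-j|/8}c_i .$$
Finally, $\|\eta|S_t|^{1/2}\|_{(8)}^2=\|\eta|S_t|\eta\|_{(4)}\le C\sum_j2^{-j}\|\eta p_j\|_{(8)}^2\le C\sum_i c_i^2$. The factors $\zeta$ are contractions that commute with $|S_t|$. ∎

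### 4.2 Changing the cut-off

**Proposition 4.3.** *There is $\beta>0$ such that, outside a set of probability $Ce^{-K^\beta}$,*
$$|\delta U_K|+\|\delta S_m(f)\|\le K^{-\beta}.$$

*Proof.* Let $\mu=K^{1/200}$ and $k_0=6400$, so that $\mu^{-k_0/32}=1/K$. We apply (2.4) to finitely many polynomials of bounded degree, each time with $r$ a positive power of $\mu$, and we discard the exceptional sets. We also discard those of Lemma 4.1, for both cut-offs. The term $\delta P_K$ is controlled by Proposition 3.1.

*The propagator.* In (4.1) with $t=\mu$, the terms with $k>k_0$ add up to $O(1/K)$ in $\|\cdot\|_{(4)}$. For $k\le k_0$, by (1.3), $\|\delta T_k\|_{(4)}^4$ is an alternating sum of loops with four blank vertices, which differ only in their cut-offs. By (2.2) and Lemma 2.3, its expectation is $O(\mu^2K^{-1/4})$. Therefore
$$\|\delta S_\mu(f)\|_{(4)}\le C\mu K^{-1/16}.$$
Denote by a prime the operators with the second cut-off. For $m\le t\le\mu$, the resolvent identity gives
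$$S_t(f)-S_t(f)'=\big(1+(\mu-t)S_t(f)\big)\big(S_\mu(f)-S_\mu(f)'\big)\big(1+(\mu-t)S_t(f)'\big).$$
By (1.3), it follows that
$$\|\delta S_t(f)\|_{(4)}\le C\mu^3K^{-1/16},\qquad\|S_t(f)\|_{(4)}\le C\mu,\qquad|\delta\,\mathrm{Tr}\,S_t(f)^4|\le C\mu^6K^{-1/16}.\tag{4.3}$$

*The determinant.* We have $\partial_t^4\Lambda(t)=-6\big(\mathrm{Tr}\,S_t(f)^4-Y_t\big)$. Here $Y_t$ is the Taylor polynomial of degree six of $\mathrm{Tr}\,S_t(f)^4$ in $f$; it is a sum of loops with four blank vertices. Taylor's formula in the mass gives
$$\Lambda(m)=\sum_{j=0}^3\frac{(m-\mu)^j}{j!}\,\partial_t^j\Lambda(\mu)-\int_m^\mu(t-m)^3\big(\mathrm{Tr}\,S_t(f)^4-Y_t\big)\,dt .$$
We bound the change of each term.

- By (4.3), the trace contributes $O(\mu^{10}K^{-1/16})=O(K^{-1/80})$.
- The integral involving $Y_t$ is a polynomial. By Lemma 2.3 its change is $O(\mu^5K^{-1/8})$ in $L^2$.
- We differentiate (4.2) term by term. The derivative $\partial_t^jX_k(\mu)$ is a sum of at most $(k+2)^3$ loops, each bounded by $C\|A_\mu\|_{(8)}^k$. So the terms with $k>k_0$ contribute $O(\mu^3/K)$. For $8\le k\le k_0$, all unions of loops have dimension at most $-1$. By Lemma 2.3, these terms change by $O(\mu^4K^{-1/8})$ in $L^2$.

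The claim follows from (2.4). ∎

### 4.3 Stability

**Proposition 4.4.** *For all $1\le p<\infty$ and $\varepsilon>0$, $\ \mathbb Ee^{pU_K}\le C\exp(K^\varepsilon)$ for $K$ large.*

*Proof.* Let $\mu=K^{\varepsilon/7}$, with $\varepsilon<1$. Below, $\varepsilon'>0$ is arbitrarily small. We estimate $U_K(\phi+h)$ for typical $\phi$ and arbitrary $h\in H^1$. Put $f=g\phi$, $\eta=gh$ and $T_k=T_k(\mu)$. Let $\|h\|_*^2=\langle h,\lambda_Kh\rangle\ge c\|h\|_{H^1}^2$ be the Cameron–Martin norm.

**The concavity inequality.** Let $\mathcal R=(\mu^2+\mathcal D_f^2)^{-1}=S_\mu(f)S_\mu(f)^*$. Positive matrices satisfy
$$\mathrm{Tr}\log Y'\le\mathrm{Tr}\log Y+\mathrm{Tr}\,Y^{-1}(Y'-Y).$$
Apply this to $Y'=m^2+\mathcal D_{f+\eta}^2$ and $Y=\mu^2+\mathcal D_f^2$, with the Dirac operators restricted to finitely many momenta. Use (1.3), and then remove the restriction; the factorization $[f]=wFw$ ensures that all terms converge. The result is
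$$\ell_m(f+\eta)\le\ell_\mu(f)+d\ell_\mu(f)\eta+\tfrac12\mathrm{Tr}\,\mathcal R[\eta]^2-\tfrac12(\mu^2-m^2)\mathrm{Tr}(\mathcal R-R_\mu)+C\mu^3 .$$
The last term bounds the sum $2\sum_k\big(\log\frac{k^2+\mu^2}{k^2+m^2}-\frac{\mu^2-m^2}{k^2+\mu^2}\big)$.

Let $U^\mu=P^\mu+\Lambda(\mu)$ be $U_K$ with $\ell_\mu$ in place of $\ell_m$. Then
$$\begin{aligned}U_K(\phi+h)\le{}&U^\mu(\phi)+dU^\mu(\phi)h+\tfrac12\mu^2|\mathrm{Tr}(\mathcal R-R_\mu)|+C\mu^3\\&+\tfrac12\big(\mathrm{Tr}\,\mathcal R[\eta]^2-\langle\eta,B_K\eta\rangle-\nu_K\|h\|_2^2\big).\end{aligned}\tag{4.4}$$

**Typical fields.** We have $P^\mu-P_K=-\sum_{k=2,4,6}(X_k(\mu)-X_k(m))/k$. From the explicit kernel, $|\nabla(R_\mu-R_m)|\le C\mu^2$.

It follows that the bubbles with masses $\mu$ and $m$ differ by at most $C\mu^2(|x|+1/K)^{-2}$. So the term $k=2$ has mean $O(\mu^2\log K)$ and variance $O(\mu^4)$. Likewise, the fermion lines differ by at most $C\mu^2(|x|+1/K)^{-1}$. For $k=4,6$ we expand the difference telescopically; this lowers the dimension of each loop by one, and Lemma 2.2 applies to the second moment. Thus
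$$\|P^\mu\|_{L^2}\le C\mu^2K^{\varepsilon'}.$$
Since $P^\mu$ has degree six, $\mathbb E\|dP^\mu\|^2\le6\|P^\mu\|_{L^2}^2$, in the norm dual to $\|\cdot\|_*$.

Next let $Q=\sum_{k+l=2}T_kT_l^*$, and let $\tau(x,y)$ be the spinor trace of the kernel of $\zeta Q\zeta$. Let $\varrho_2$ be the probability measure with which $\zeta^2$ convolves, and set
$$\mathfrak t^2=\int dx\,\varrho_2(dy)\,|\tau(x,x+y)|^2.$$
We claim that $\mathbb E\,\mathfrak t^2+\mathbb E|\mathrm{Tr}\,Q|^2\le CK^{\varepsilon'}$. For $\mathrm{Tr}\,Q$ this follows from (2.2) and Lemma 2.2.

In $\tau$, every fermion line is bounded by $C(|x|+1/K)^{-2}$, so in the bound we may set $y=0$. The graphs of $\mathbb E|\tau|^2$ then consist of two loops with four vertices, sharing one vertex, and two boson lines. Their dimensions are as follows:

- a set containing neither loop obeys the second case of (2.2);
- a set containing one loop and $j\le2$ further vertices has $D\le n_B-1-j\le0$;
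- the full set has $D=16+2-18=0$.

Lemma 2.2 proves the claim.

By Chebyshev's inequality and Lemma 4.1, for large $K$ there is a set $\mathcal G$ of probability at least $\frac12$ on which
$$\|A_\mu\|_{(8)}\le\mu^{-1/32},\qquad |P^\mu|+\|dP^\mu\|\le\mu^3,\qquad \mathfrak t+|\mathrm{Tr}\,Q|\le\mu^{1/8}.$$

**The first line of (4.4).** Let $\phi\in\mathcal G$. By (4.2) and Lemma 4.2, $|\Lambda(\mu)|\le1$ and $|d\Lambda(\mu)h|\le C\|h\|_*$.

Expand $\mathcal R=\sum_{k,l} T_kT_l^*$. Odd orders do not contribute to traces. For $k+l\ge4$ we have $|\mathrm{Tr}\,T_kT_l^*|\le\|S_\mu\|_{(4)}^2\|A_\mu\|_{(8)}^{k+l}$. So the first line of (4.4) is at most $C\mu^3(1+\|h\|_*)$.

**The second line of (4.4).** We use the same expansion in $\mathrm{Tr}\,\mathcal R[\eta]^2$.

*Order zero.* The measure $\varrho_2$ and the kernel $\zeta^2R_\mu$ on $\mathbb R^3$ are positive, and the periodic images are bounded. Therefore
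$$\mathrm{Tr}\,R_\mu[\eta]^2\le\big(4\zeta^4R_\mu(0)+C\big)\|\eta\|_2^2 .$$
Since $\mu\le K$, we have $\zeta^4(R_m-R_\mu)(0)\ge c(\mu-m)$. By (1.4) the linear divergence cancels, and
$$\mathrm{Tr}\,R_\mu[\eta]^2-\langle\eta,B_K\eta\rangle\le-(c\mu-C)\|\eta\|_2^2+\langle\eta,\Pi_K\eta\rangle .$$
The last term is at most $C\|\eta\|_2\|\eta\|_{H^1}$.

*Order two.* This term is at most $\mathfrak t\|\eta\|_4^2\le C\mu^{1/8}\|\eta\|_2^{1/2}\|\eta\|_{H^1}^{3/2}$.

*Orders four and higher.* Each term is at most $\|[\eta]|S_\mu|^{1/2}\|_{(8)}^2\,\|S_\mu\|_{(4)}\,\|A_\mu\|_{(8)}^{k+l}$. By Lemma 4.2, their sum is at most $C\mu^{-1/8}\|\eta\|_{H^1}^2$.

Finally, $|\nu_K|\|h\|_2^2\le CK^{\varepsilon'}\|\eta\|_2^2$. By Young's inequality, the term $-c\mu\|\eta\|_2^2$ absorbs all the $L^2$ norms, leaving an arbitrarily small multiple of $\|h\|_*^2$. For large $K$ we obtain
$$U_K(\phi+h)\le C_p\mu^6+\frac1{4p}\|h\|_*^2\qquad\text{for all }\phi\in\mathcal G,\ h\in H^1.$$

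**Conclusion.** Borell's inequality [Bo] states that, if $\mathcal G$ has probability at least $\frac12$, then $\mathcal G+\{\|h\|_*\le r\}$ has probability at least $1-e^{-r^2/2}$. Hence
$$\mathbb P\big(pU_K>pC_p\mu^6+r^2/4\big)\le e^{-r^2/2}.$$
Integration over $r$ gives the claim. ∎

## 5. Proof of Theorem 1.1

Split the probability space according to Proposition 4.3. On the exceptional set use Hölder's inequality and Proposition 4.4, with $\varepsilon=\beta/2$. This gives
$$\|e^{U_{K'}}-e^{U_K}\|_{L^p}\le CK^{-\beta}\big(1+\|e^{U_K}\|_{L^p}\big)\qquad(K\le K'\le2K).$$
Iterating along $K,2K,4K,\dots$ shows that $e^{U_K}$ is bounded in $L^p$, and then that it is Cauchy.

By Proposition 4.3, $U_K$ converges in probability to a finite limit $U$. By the same proposition and (1.3), $S_m(g\phi_K)$ converges in norm to some $\mathsf S$. More precisely,
$$\|e^{U_K}-e^U\|_{L^p}+\big\|\,\|S_m(g\phi_K)-\mathsf S\|\,\big\|_{L^p}\le C_pK^{-\beta}.\tag{5.1}$$
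The two cut-offs were allowed to have different directions, so the limits do not depend on $n$. The term $\mathfrak f(\lambda_K)$ converges by Appendix A. With (3.1), this proves items 1 and 2.

At fixed $K$, $U_K\to0$ in probability as $g\to0$. Since (5.1) and the $L^p$ bounds are uniform in $g$, item 3 follows. ∎

To prove that the theory is interacting we need one more estimate.

**Lemma 5.1.** *Let $u,v$ be smooth and let $K=g^{-2/\beta}$. As $g\to0$, in every $L^p$ with $p<\infty$,*
$$\langle u,\mathsf Sv\rangle=\langle u,S_mv\rangle-ig\langle u,S_m[\phi_K]S_mv\rangle+O(g^2).$$

*Proof.* By (5.1) we may replace $\mathsf S$ by $S_m(g\phi_K)$. By Lemma 4.1 and (2.4), $\|A_m\|_{(8)}\le g^{2/3}$ outside a set whose probability is smaller than any power of $g$. That set is negligible by (1.3).

On its complement, the terms of (4.1) with $k\ge3$ add up to $O(g^2)$. The term $\langle u,T_2(m)v\rangle$ is $O(g^2)$ in $L^p$, by Lemma 2.3 for open chains. ∎

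## 6. Proof of Theorem 1.3

A *box* $L=(L_1,L_2,L_3)$ is a rectangular torus with antiperiodic fermions. More generally, let $\mathbb T(T,s)$ be generated by $(T,s,0)$, $(0,L_2,0)$ and $(0,0,L_3)$, with $\sigma=-1$ on the generators.

Let $\theta_i$ be a reflection of the $i$-th coordinate. It induces the antilinear, order-reversing map $\Theta_i$ given by
$$\phi(h)\mapsto\phi(\bar h\circ\theta_i),\qquad\psi(u)\mapsto\bar\psi(\gamma_iu\circ\theta_i),\qquad\bar\psi(v)\mapsto\psi(\gamma_iv\circ\theta_i).$$
On monomials, reflections in different directions commute up to a sign.

The next lemma is the standard Feynman–Kac formula for a boson–fermion model with cut-off [OS1, Se]. We recall its derivation in Appendix B.

**Lemma 6.1.** *Fix $L_2,L_3$ and a cut-off with direction $e_1$. There are a self-adjoint operator $H$, with $e^{-TH}$ of trace class, and unitary translations $\mathcal U_s$ commuting with it, such that*
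$$Z_K(\mathbb T(T,s))=\mathrm{Tr}\,(\mathcal U_se^{-TH}).$$
*To each polynomial $F$ supported in a slab of width $b$ there corresponds a Hilbert–Schmidt operator $\hat F$. One has $\hat1=e^{-bH}$, and $\Theta_1F$ corresponds to $\hat F^*$. If $F_j$ is supported in $(j-1)b<x_1<jb$ and $rb\le T$, then*
$$Z_K\,\langle F_r\cdots F_1\rangle_K=\mathrm{Tr}\,\big(\mathcal U_se^{-(T-rb)H}\hat F_r\cdots\hat F_1\big).$$

The same holds in the other two directions. By Theorem 1.1, inequalities obtained with different directions all pass to the same limiting quantities.

### 6.1 Doubling the torus

Let $2_iL$ be the box with the $i$-th side doubled, and set
$$d_i(L)=2\log Z(L)-\log Z(2_iL).$$
At finite cut-off in direction $i$, let $E_0\le E_1\le\dots$ be the eigenvalues of $H$, and let $x(T)=\sum_{r\ge1}e^{-T(E_r-E_0)}$. Then
$$e^{d_i(L)}=\frac{(1+x(L_i))^2}{1+x(2L_i)},\qquad x(2T)\le\min\{x(T),x(T)^2\}.$$
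Hence
$$x(L_i)\le e^{d_i(L)}-1,\qquad d_i(L)\le2x(L_i).\tag{6.1}$$
In the limit $K\to\infty$ we obtain
$$d_i\ge0,\qquad d_i(2_iL)\le3d_i(L)^2\le d_i(L)\quad\text{if }d_i(L)\le\tfrac1{10}.\tag{6.2}$$
For $i\ne l$, the definition gives
$$d_i(2_lL)=2d_i(L)-2d_l(L)+d_l(2_iL)\le2d_i(L)+d_l(2_iL).\tag{6.3}$$

Let $a_j=2^ja_0$, where $a_0\ge1$ is a power of two. A box has *level* $j$ if $L_i=s_in_ia_j$, with $s_i\in\{1,5,25\}$ and $n_i\in\{1,2\}$. The factors $5$ and $25$ are needed only for rotation invariance. Let $\epsilon_j$ be the maximum of the $d_i$ over the boxes of level $j$.

**Lemma 6.2.** *If $\epsilon_j\le10^{-3}$, then $\epsilon_{j+1}\le243\,\epsilon_j^2$.*

*Proof.* Fix the $s_i$, and label boxes by $(n_1,n_2,n_3)$. For $n\in\{1,2\}$, (6.3) gives
$$d_1(1,4,n)\le2d_1(1,2,n)+d_2(2,2,n)\le3\epsilon_j ,$$
and likewise after permuting the directions. Using (6.2) as well,
$$d_1(1,4,4)\le2d_1(1,2,4)+d_2(2,2,4)\le6\epsilon_j+d_2(2,1,4)\le9\epsilon_j .$$
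Thus
$$d_1(1,n_2,n_3)\le9\epsilon_j\qquad\text{for }n_2,n_3\in\{1,2,4\}.\tag{6.4}$$
Apply (6.2) once or twice in direction $1$. The other directions are identical. ∎

At $g=0$, $\log Z=\mathfrak f(k^2+M^2)+\mathfrak f_F$ is exponentially small in $a_0$ on the boxes of level $0$ and on their doubles. There are finitely many such boxes. By Theorem 1.1 we can fix first $a_0$ and then $g_0$ so that $|\log Z|\le10^{-4}$ on all of them. Then $\epsilon_0\le10^{-3}$, and
$$\epsilon_j\le10^{-3}\,4^{1-2^j}.\tag{6.5}$$

Doubling a side of a box of level $j$ lowers $|L|^{-1}\log Z(L)$ by at most $\epsilon_j$, and each level involves at most three doublings. Hence, for boxes of every level,
$$\log Z(L)\ge-|L|.\tag{6.6}$$

### 6.2 Correlation functions

Let $b\ge1$ be a power of two, and let $F$ be a monomial supported in $(0,b)^3$. Consider a box with $L_i=r_ib$, where the $r_i$ are even. Let $F^\#$ be the product of the copies of $F$ obtained by successive reflections into all $r=r_1r_2r_3$ cubes. It is defined up to a sign. With $L_b=(2b,2b,2b)$, set
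$$\mathfrak n_b(F)=2e^{b^3}\big(Z(L_b)\,|\langle F^\#\rangle_{L_b}|\big)^{1/8}.$$
This is a quantity on a fixed torus, so Theorem 1.1 controls it.

**Lemma 6.3.** *Let $L$ have level $j+1$, with $a_j\ge b$. Consider the Hamiltonians in direction $1$ with cross-section $(L_2,L_3)$. For large $K$ the ground state $\Omega$ is unique. Set $\omega_K(F)=e^{bE_0}\langle\Omega,\hat F\Omega\rangle$. Then, for all $T\ge L_1$ and all $s$,*
$$\limsup_Ke^{bE_0}\|\hat F\|\le\mathfrak n_b(F),\qquad \limsup_K\big|\langle F\rangle_{\mathbb T(T,s)}-\omega_K(F)\big|\le C\,\mathfrak n_b(F)\,\epsilon_j,$$
*with an absolute constant $C$. The same holds in the other directions.*

*Proof.* By (6.1) and (6.4), $\limsup_Kx(L_1/2)\le10\epsilon_j<1$. In particular $\Omega$ is unique.

Let $F_1$ be the product of the $r_1$ reflected copies of $F$ along direction $1$. By Lemma 6.1,
$$\|\hat F\|^{r_1}\le\|\hat F\|_{(r_1)}^{r_1}=Z_K(L)\,|\langle F_1\rangle_{K,L}|\le2e^{-L_1E_0}|\langle F_1\rangle_{K,L}| .$$
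Hölder's inequality for traces, applied in direction $2$ and then in direction $3$, gives the chessboard estimate
$$|\langle F_1\rangle_L|^{1/r_1}\le|\langle F^\#\rangle_L|^{1/r}.$$

In each direction $i$, the quantity $Z_K|\langle F^\#\rangle_K|$ equals $\|\hat Y\|_{(r_i)}^{r_i}$, for an operator $\hat Y$ that does not depend on $r_i$. We use $\|\hat Y\|_{(r_i)}\le\|\hat Y\|_{(2)}$ in the three directions in turn, and get
$$\big(Z(L)|\langle F^\#\rangle_L|\big)^{1/r}\le\big(Z(L_b)|\langle F^\#\rangle_{L_b}|\big)^{1/8}.$$
By (6.6), $Z(L)^{-1/r}\le e^{b^3}$. This proves the first bound.

For the second, let $\mathcal U_s\Omega=c\,\Omega$, with $|c|=1$. Then
$$e^{TE_0}\,\mathrm{Tr}\big(\mathcal U_se^{-(T-b)H}\hat F\big)=c\,\omega_K(F)+O\big(e^{bE_0}\|\hat F\|\,x(T-b)\big),$$
and $e^{TE_0}Z_K=c+O(x(T))$. Take the ratio, and note that $T-b\ge L_1/2$. ∎

**Existence of the limit.** By Lemma 6.3, changing one side of a box within level $j+1$ changes $\langle F\rangle$ by $O(\mathfrak n_b(F)\epsilon_j)$. Any two boxes of one level are joined by three such moves, and consecutive levels have boxes in common. Hence the limit $\langle F\rangle$ exists along all these boxes. For $L$ of level $j+1$,
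$$|\langle F\rangle-\langle F\rangle_L|\le C\,\mathfrak n_b(F)\,4^{-2^j}.\tag{6.7}$$
Translation invariance and graded symmetry are inherited from the tori.

**Growth.** If $h$ is real and supported in a unit cube, Theorem 1.1 and the Cauchy–Schwarz inequality give $\mathfrak n_1(\phi(h)^n)\le(C\sqrt n\,\|h\|_2)^n$. By Lemma 6.3 this bounds the moments of $\phi(h)$, uniformly in the box.

On each torus the boson measure is positive, and Hadamard's inequality bounds the determinant in Theorem 1.1. With a partition of unity and Hölder's inequality, we get
$$\Big|\Big\langle\prod_{i\le n}\phi(h_i)\prod_{j\le k}\psi(u_j)\bar\psi(v_j)\Big\rangle\Big|\le C^{n}m^{-k}\sqrt{n!}\,\prod_i\|\langle x\rangle^4h_i\|_\infty\prod_j\|u_j\|_2\|v_j\|_2.\tag{6.8}$$
This proves item 1 and the linear growth condition of [OS2].

### 6.3 The axioms and the mass gap

**Reflection positivity.** If $F$ is supported in $0<x_1<b$, then
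$$\omega_K(F\,\Theta_1F)=e^{2bE_0}\|\hat F^*\Omega\|^2\ge0 .$$
By Lemma 6.3 this passes to the limit.

**Mass gap.** Use the cubes of side $a_{j+1}$. For large $K$, (6.5) gives
$$e^{-a_j(E_1-E_0)}\le x(a_j)\le4^{-2^j},$$
so that $E_1-E_0\ge m_0:=1/a_0$. Let $F,F'$ be monomials supported in $(0,b)^3$, and let $F'_t$ be the translate of $F'$ by $(b+t)e_1$, with $t\ge0$. The spectral theorem for $H$ and Lemma 6.3 give, in the limit,
$$|\langle F'_t\,F\rangle-\langle F'\rangle\langle F\rangle|\le\mathfrak n_b(F)\,\mathfrak n_b(F')\,e^{-m_0t}.\tag{6.9}$$

**Rotation invariance.** Let $a=a_{j+1}$, and let $\mathcal O$ be the rotation about the third axis by the angle $\arctan\frac43$. It maps the cube of side $5a$ to the torus generated by
$$z_1=(3a,4a,0),\qquad z_2=(-4a,3a,0),\qquad (0,0,5a).$$
The vectors $z_1,z_2$ generate the same lattice as
$$3z_1+2z_2=(a,18a,0),\qquad 4z_1+3z_2=(0,25a,0),$$
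and $\sigma=-1$ on both. So the rotated cube is $\mathbb T(a,18a)$, with cross-section $(25a,5a)$.

Apply Lemma 6.3 to the box $(a,25a,5a)$. It shows that the correlations on the rotated cubes also converge to $\langle\cdot\rangle$. By Remark 1.2, the limit is therefore covariant under $\mathcal O$, lifted to the spin group.

The angle is an irrational multiple of $\pi$, and the same argument applies to the other axes. These rotations generate a dense subgroup, and (6.8) gives covariance under all rotations. Together with (6.9), this also gives clustering in every direction. Item 2 is proved.

The reconstruction theorem [OS2] now yields a Wightman theory. The vectors given by compactly supported monomials span a dense subspace of its Hilbert space. By (6.9), after subtraction of the vacuum component their spectral measures are supported in $[m_0,\infty)$. This proves item 3.

### 6.4 The theory is interacting

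Let $D_0=\gamma\cdot\partial+m$. Choose $h,u,v$ supported in $(0,1)^3$, with $h$ real and with $u,v$ of disjoint supports, such that on $\mathbb R^3$
$$c_\infty=-i\int(R_Mh)\;u^*\gamma_4S_mv\;\ne0 .$$
Let $F=\phi(h)\,\psi(D_0^*u)\,\bar\psi(v)$. Since $\langle D_0^*u,S_mv\rangle=\langle u,v\rangle=0$, Lemma 5.1 gives, on each fixed cube $L$,
$$\langle F\rangle_L=g\,c_L+o(g).\tag{6.10}$$
Here $c_L$ is the same integral computed on $L$, and $c_L\to c_\infty$ as $L$ grows.

We claim that $\mathfrak n_1(F)=O(g)$. A reflection turns $\psi(D_0^*u)\bar\psi(v)$ into $\psi(\tilde v)\bar\psi(D_0\tilde u)$, where the tilde denotes the reflected test function. So the determinant in $\langle F^\#\rangle$ has four rows of each of the types $D_0^*u$ and $\tilde v$, and four columns of each of the types $v$ and $D_0\tilde u$. All sixteen supports are disjoint. By Lemma 5.1, in every $L^p$:

- the entries $(\tilde v,v)$ are $O(1)$;
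- the entries $(D_0^*u,v)$ and $(\tilde v,D_0\tilde u)$ are $O(g)$;
- the entries $(D_0^*u,D_0\tilde u)$ are $O(g^2)$, because $\langle u,D_0\tilde u\rangle$ and $\langle u,[\phi_K]\tilde u\rangle$ both vanish.

Each row $D_0^*u$ and each column $D_0\tilde u$ thus carries a factor $g$. So the determinant is $O(g^8)$, which proves the claim.

By (6.7) and (6.10), for the cube $L$ of side $a_{j+1}$,
$$\limsup_{g\to0}\big|g^{-1}\langle F\rangle-c_L\big|\le C\,4^{-2^j}.$$
Letting $j\to\infty$ gives $\langle F\rangle=gc_\infty+o(g)$. After reducing $g_0$, this is nonzero for $0<g\le g_0$. The boson measure is even, so $\langle\phi(h)\rangle=0$ and $\langle F\rangle$ is a truncated function. This proves item 4. ∎

## Appendix A. Bounds for the propagators

**The fermion.** On $\mathbb R^3$, $R_t(x)=e^{-t|x|}/4\pi|x|$. Hence $|\nabla^rS_t(x)|\le C_r|x|^{-2-r}e^{-t|x|/2}$ and $tR_t(x)\le Ct^\theta|x|^{\theta-2}$.

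The operator $\zeta^j$ averages over distances at most $1/K$. For $|x|\ge2/K$ this gives (2.1), and the mean value theorem gives the bounds on $\delta s$.

Now let $|x|\le2/K$ and $j\ge1$. The Fourier transform of $S_t$ along $n^\perp$ is bounded, uniformly in $t$ and $x\cdot n$. Thus $|s(x)|\le C\int|\hat\varrho(p/K)|^jd^2p\le CK^2$. The bound on $s^e$ holds because $|y|^{\theta-2}$ is locally integrable in the plane. In this region $(K|x|)^{-1/4}\ge c$, so the bounds on $\delta s$ follow from those on $s$.

**The boson.** By the above,
$$B_K\le C|x|^{-4}e^{-c|x|},\qquad|\delta B_K|\le CK^{-1/4}|x|^{-17/4}e^{-c|x|}.$$
Since $\Pi_K(k)=\int B_K(x)(1-\cos kx)\,dx$, we get, for $|\alpha|\ge1$,
$$\Pi_K\le C|k|,\qquad|\delta\Pi_K|\le CK^{-1/4}\langle k\rangle^{5/4},\qquad|\partial^\alpha\Pi_K|+K^{1/4}|\partial^\alpha\delta\Pi_K|\le C_\alpha\langle k\rangle^{1/4}.$$
It follows that all derivatives of positive order of $(\lambda_K\lambda_{K'})^{-1/2}-(k^2+M^2)^{-1}$ are $O(\langle k\rangle^{-15/4})$. Their changes carry an extra factor $K^{-1/4}$.

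These derivatives remain integrable after multiplication by $\langle k\rangle^{1/2}$. So $x^\alpha(G-R_M)$ and $K^{1/4}x^\alpha\delta G$ are bounded in $C^{1/2}$ for $|\alpha|\ge1$. This gives the bounds on $G$. Summing over periodic images completes the proof of Lemma 2.1.

**The free energy.** For $|\alpha|=2$, $\partial^\alpha\Pi_K$ is bounded. For $|\alpha|\ge3$ it converges in $L^2$, because $x^\alpha B_K$ does.

A fourth derivative of $\log\lambda_K$ is a sum of products of factors $\partial^\alpha\lambda_K/\lambda_K$. If all factors have $|\alpha|\le2$, the product is $O(\langle k\rangle^{-4})$. Otherwise it is integrable by the Cauchy–Schwarz inequality. So these derivatives converge in $L^1$ as $K\to\infty$, and their limits are continuous in $g$.

Hence $(\log\lambda_K)^\vee(z)=O(|z|^{-4})$, and $\mathfrak f(\lambda_K)$ converges to a limit that is continuous in $g$ and independent of $n$. The same bounds give $\check q_K(x)=O(|x|^{-4})$ at fixed $K$, which justifies the Poisson summation in Section 3.

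## Appendix B. The trace formulas

On the cross-section, let $H_B$ be the free boson Hamiltonian of mass $M_K$. Let $H_F\ge0$ be the second quantization of $\gamma_1(\gamma_2\partial_2+\gamma_3\partial_3+m)$, with field $\Psi$. Set
$$H=H_B+H_F+g\int\phi(y)\,(\zeta\Psi)^\dagger(y)\,i\gamma_1\gamma_4\,(\zeta\Psi)(y)\,d^2y+\text{const}.$$
The fermion bilinear is a smooth function of $y$ with values in the bounded self-adjoint operators. So the interaction is bounded relative to $(H_B+1)^{1/2}$. It follows that $H$ is self-adjoint and that $e^{-TH}$ is of trace class.

For the free traces, use the fact that the inverse Fourier transform of $\log(k_1^2+\omega^2)$ is $-e^{-\omega|x_1|}/|x_1|$ for $x_1\ne0$. It shows that the terms of $\mathfrak f(k^2+M_K^2)+\mathfrak f_F$ with $z\cdot e_1\ne0$ add up to $\log\mathrm{Tr}\,\mathcal U_se^{-T(H_B+H_F)}$. The other terms, and $e_K|\mathbb T|$, are $T$ times a number that does not depend on $T$ or $s$. They fix the constant in $H$.

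Now apply the Feynman–Kac formula to the boson. For a fixed path, the fermions evolve under a quadratic Hamiltonian with a time-dependent trace class perturbation. The ratio of the fermionic trace to the free one is entire in $g$.

By Wick's theorem, the logarithm of this ratio has the Taylor series $\sum_{k\ge2}(-1)^{k+1}X_k/k$; the first-order term vanishes by the spinor trace. So the ratio equals $\det_2(1+iS_m[g\phi])$. In the same way, time-ordered insertions of $\psi=\Psi$ and $\bar\psi=\Psi^\dagger\gamma_1$ give the determinant in (1.2).

Define $\hat F$ by the same path integral over its slab, with these insertions. The Markov property gives the product formula of Lemma 6.1, and reversing the path gives the adjoint. Finally, $\mathrm{Tr}\,\hat F\hat F^*$ is an unnormalized correlation on a torus of length $2b$. It is finite, because at fixed $K$ the determinant grows at most exponentially in a norm of the Gaussian field.
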